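\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\usepackage{mathrsfs}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sZ}{\mathscr{Z}}
\newcommand{\sJ}{\mathscr{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Bad}{\mathbf{Bad}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\newcommand{\av}[2]{\left\langle #1\right\rangle_{#2}}

\title[Positive minima of forms]{Positive minima of forms of degree $n$ in $n$ variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a nonsingular real form of degree $n$ in $n\ge3$ variables. We prove that the lattices on whose nonzero points $|F|$ is bounded away from zero form a set of full Hausdorff dimension. Hence the star body $\{|F|<1\}$ is always of finite type, and the analogue of Oppenheim's conjecture fails when the number of variables equals the degree. It also fails for diagonal forms. More generally, we extend Schmidt's theorem on badly approximable linear subspaces to compact submanifolds of projective space.
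\end{abstract}

\maketitle

\section{Introduction}

Let $X_n=\SL_n(\RR)/\SL_n(\ZZ)$ be the space of unimodular lattices in $\RR^n$. A real form $F$ in $n$ variables is \emph{nonsingular} if $\nabla F\ne0$ on $\RR^n\setminus\{0\}$. A subset of a manifold is \emph{thick} if it meets every nonempty open set in a set of full Hausdorff dimension. Our main result is the following.

\begin{theorem}\label{main}
Let $n\ge3$ and let $F$ be a nonsingular real form of degree $n$ in $n$ variables. Then
\[
\Bad(F):=\Big\{\Lambda\in X_n:\ \inf_{x\in\Lambda\setminus\{0\}}|F(x)|>0\Big\}
\]
is thick. So is the intersection of countably many such sets.
\end{theorem}

The degree $n$ is the borderline case. If $F$ is nonsingular and indefinite of degree $d$, then $\Bad(F)$ has full measure for $d>n$, measure zero for $d=n$, and less than full dimension for $d<n$ (Proposition \ref{sharp}). Theorem \ref{main} decides two classical questions in this borderline case.

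The first comes from Mahler's theory of star bodies \cite{Mah}. Is the body $\{|F|<1\}$ of \emph{finite type}, that is, does some lattice meet it only at the origin? For $d>n$ the body has finite volume, and the Minkowski--Hlawka theorem applies. For $d=n$ its volume is infinite, but Theorem \ref{main} shows that it is still of finite type.

The second is Oppenheim's problem in higher degree. Must an indefinite form that is not proportional to a rational form take arbitrarily small values at nonzero integer points? Margulis \cite{Mar} proved this for nondegenerate quadratic forms with $n\ge3$. The method of Davenport and Heilbronn \cite{DH} gives it for diagonal forms with $n>2^d$, and a count of values suggests that $n>d$ should suffice for such forms. By Theorem \ref{main} the answer is negative for $n=d$. We show that it remains negative for diagonal forms.

\begin{theorem}\label{diag}
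For every $n\ge3$, the set of $(a_1,\dots,a_n)\in\RR^n$ such that
\[
\inf_{x\in\ZZ^n\setminus\{0\}}|a_1x_1^n+\dots+a_nx_n^n|>0
\]
is thick.
\end{theorem}

For example, there are algebraically independent $\alpha,\beta$ for which $|x^3+\alpha y^3+\beta z^3|$ is bounded away from zero on $\ZZ^3\setminus\{0\}$. To our knowledge, no example with $\alpha$ or $\beta$ irrational was known. The singular cubic $x_1x_2x_3$ behaves in the opposite way. A conjecture going back to Cassels and Swinnerton-Dyer \cite{CSD}, which implies Littlewood's conjecture, says that $\Bad(x_1x_2x_3)$ consists of lattices coming from cubic fields. Einsiedler, Katok and Lindenstrauss \cite{EKL} proved that this set has dimension $2$, whereas $\dim X_3=8$.

Theorem \ref{main} is a case of a geometric statement. Give $\PP^{n-1}$ the metric $\angle(x,y)=|x\wedge y|/(|x||y|)$, the sine of the angle between two lines. Call a nonempty closed set $\cM\subset\PP^{n-1}$ an \emph{$m$-set} if there is $C$ such that, for $0<\delta\le s$, the intersection of $\cM$ with any ball of radius $s$ can be covered by $C(s/\delta)^m$ balls of radius $\delta$. Compact $C^1$ submanifolds of dimension $m$ and Ahlfors $m$-regular sets are examples.

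\begin{theorem}\label{geom}
Let $n\ge3$, $0<m<n-1$ and $\kappa=n-1-m$. For every $m$-set $\cM\subset\PP^{n-1}$, the set
\[
\Bad(\cM):=\Big\{\Lambda\in X_n:\ \inf_{x\in\Lambda\setminus\{0\}}|x|^{n/\kappa}\angle(x,\cM)>0\Big\}
\]
is thick. So is the intersection of countably many such sets with the same $m$.
\end{theorem}

The study of badly approximable objects through dimension and games began with Jarn\'\i k \cite{Ja} and Schmidt \cite{Sc}. For later developments see \cite{BPV,An,AGGL,BNY} and the recent papers \cite{Wu,DS}. These works concern approximation to a single point or linear subspace, possibly required to lie on a manifold. In Theorem \ref{geom} the lattice has to stay away from the whole manifold at once. The closest earlier results that we know are the following.
\begin{enumerate}
\item When $\cM$ is a linear subspace, Theorem \ref{geom} is Schmidt's theorem on badly approximable matrices \cite{Sc}. The case $n=2$ of Theorem \ref{main} amounts to Jarn\'\i k's theorem. The minima of binary forms of higher degree were studied by Kotsovolis \cite{Ko}.
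\item Small values of a form on almost every lattice are well understood; see Athreya--Margulis \cite{AM2}, Ghosh--Kelmer \cite{GK} and Kleinbock--Skenderi \cite{KS}. For $d=n$, the metric theory gives $|F(x)|\ge(\log|x|)^{-1-\varepsilon}$ for all large $x$ in almost every lattice.
\item The method of Peres and Schlag \cite{PS} applies to nonlinear problems at the borderline exponent, but it loses a logarithm; see Moshchevitin \cite{Mo}. For the two questions above, no loss can be allowed.
\end{enumerate}

Our starting point is the argument of An, Ghosh, Guan and Ly \cite[\S4]{AGGL}, which builds on \cite{BPV,An}. They sort the fractions of a number field by their scale and by a second index $k$, and they remove the $k$-th class $k$ rounds before its scale is reached. The product formula shows that a class contributes only one point to the current ball. The costs therefore form a geometric series in $k$, which can be paid in the potential game of \cite{FSU}.

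We keep this scheme. In our setting no product formula limits the number of hypersurfaces $\{g:F(gx)=0\}$ that pass through a small ball, so we make the construction itself enforce such a limit. The $k$-th class now consists of the places where the hypersurfaces begin to crowd, at $2^k$ times their own scale. The main step is Lemma \ref{key}, which says that if the classes with index greater than $k$ have been avoided, then the $k$-th class is exponentially small in $k$. Its proof uses a local form of the pairwise independence behind Rogers' formula \cite{Ro}. The way transversality is used between scales is related to C\'ordoba's $L^2$ argument \cite{Co} and to the high--low method of Guth, Solomon and Wang \cite{GSW}.

Section \ref{prelim} contains a version of the potential game and a lemma on averages. In \S\ref{special} we state a general avoidance result, Proposition \ref{avoid}, and deduce Theorem \ref{diag}. The proposition is proved in \S\ref{proof}, and Theorems \ref{geom} and \ref{main} in \S\ref{final}. Three remarks describe the scope of the results.
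\begin{enumerate}
\item For a nondegenerate indefinite quadratic form $F$ in $n\ge3$ variables, Theorem \ref{geom} gives a thick set of lattices on which $|F(x)|\gg|x|^{2-n}$. This is the critical exponent in the metric theory of Oppenheim's conjecture.
\item We prove thickness and a countable intersection property. We do not claim that the sets are winning for Schmidt's game.
\item The proof needs the resonant sets to point in many directions. It does not apply to one-parameter problems such as the one in \cite{Mo}, and it says nothing about $x_1x_2x_3$.
\end{enumerate}

\section{Preliminaries on potentials and averages}\label{prelim}

Let $E$ be the space of real $p\times q$ matrices with the Euclidean norm, where $q\ge2$, and put $D=pq$. We write $B(z,R)$ for a closed ball, $S^{(\delta)}$ for the closed $\delta$-neighborhood of a set $S$, and $\av{h}{z,R}$ for the mean value of $h$ on $B(z,R)$.

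\subsection{Obstacles and their potential}
Fix a closed cube $Q\subset E$ of diameter $\theta$.

\begin{definition}
An \emph{obstacle system} on $Q$ is a countable family of quadruples $(O_\alpha,r_\alpha,R_\alpha,p_\alpha)$, with $O_\alpha\subset E$, $0<2r_\alpha\le R_\alpha\le\theta$ and $p_\alpha>0$, such that
\begin{equation}\label{obst}
\vol\big(O_\alpha^{(r_\alpha)}\cap B(z,R_\alpha)\big)\le p_\alpha\vol B(z,R_\alpha)
\end{equation}
for every $z\in Q$ that lies in no $O_\beta$ with $r_\beta\ge2r_\alpha$. Its \emph{$\gamma$-potential} is
\[
\sup_{r>0}\ \sum_{\alpha:\ r\le r_\alpha<2r}p_\alpha(R_\alpha/r_\alpha)^\gamma .
\]
\end{definition}

Thus an obstacle is announced at scale $R_\alpha$ and removed at scale $r_\alpha$. A countable union of obstacle systems is an obstacle system, and its potential is at most the sum of the potentials. The next lemma takes the place of the potential game. The induction in its proof is that of \cite[Lemma 2.1]{PS} and \cite{BV}.

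\begin{lemma}\label{game}
There is $c_D>0$, depending only on $D$, with the following property. If $0<\gamma<1$ and an obstacle system has $\gamma$-potential at most $c_D\gamma$, then $\dim\big(Q\setminus\bigcup_\alpha O_\alpha\big)\ge D-\gamma$.
\end{lemma}

\begin{proof}
We first show that the set is nonempty whenever the potential is at most $2c_D\gamma$. A cube of level $b$ is a closed dyadic subcube of $Q$ of diameter $2^{-b}\theta$. Let $a_\alpha$ and $b_\alpha$ be the least integers with $2^{-a_\alpha}\theta\le R_\alpha$ and $2^{-b_\alpha}\theta\le r_\alpha$. Then $0\le a_\alpha<b_\alpha$ and $2^{b_\alpha-1-a_\alpha}\le R_\alpha/r_\alpha$.

Declare $Q$ alive. A cube of level $b\ge1$ is alive if its parent is alive and it meets no $O_\alpha$ with $b_\alpha=b$. Let $V_b$ be the total volume of the living cubes of level $b$. We prove by induction that $V_b\ge2^{-\gamma}V_{b-1}$.

Suppose $b_\alpha=b$. Let $Q'$ be the ancestor of level $a_\alpha$ of a living cube of level $b-1$, and let $z$ be a point of that living cube. Since $r_\beta\ge2r_\alpha$ implies $b_\beta\le b-1$, the bound \eqref{obst} holds at $z$. The cubes of level $b$ in $Q'$ that meet $O_\alpha$ lie in $O_\alpha^{(r_\alpha)}\cap B(z,R_\alpha)$. Their total volume is therefore at most $C_Dp_\alpha\vol Q'$, where $C_D$ depends only on $D$. Summing over $Q'$ and $\alpha$, and using the induction hypothesis, we get
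\[
V_{b-1}-V_b\le C_D\sum_{b_\alpha=b}p_\alpha V_{a_\alpha}\le C_DV_{b-1}\sum_{b_\alpha=b}p_\alpha(R_\alpha/r_\alpha)^\gamma\le2C_Dc_D\gamma V_{b-1}.
\]
Take $c_D=1/(4C_D)$. Since $\gamma/2\le1-2^{-\gamma}$, the induction is complete. By compactness some point lies in a living cube of every level, and this point avoids all obstacles.

Now suppose that the set in the lemma has dimension less than $D-\gamma$. Cover it by balls $U_i$ of radii $t_i\le\theta/2$ with $2^D\sum_i(t_i/\theta)^{D-\gamma}\le c_D\gamma$. The quadruples $(U_i,t_i,\theta,(2t_i/\theta)^D)$ form an obstacle system of potential at most $c_D\gamma$. Its union with the given system covers $Q$, which contradicts the first part.
\end{proof}

\subsection{Products of averages}
An \emph{average of radius $t$} is an operator $Ah(g)=\int h(g+X)\,d\mu(X)$, where $\mu$ is a probability measure on $B(0,t)$. For bounded Borel $h\ge0$, Fubini's theorem gives
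\begin{equation}\label{move}
\int_{B(z,R)}Ah\le\int_{B(z,R+t)}h,\qquad \int_{B(z,R)}h\le\int_{B(z,R+t)}Ah .
\end{equation}
Let $w(g)=\max\{0,1-\dist(g,B(z,R))/R\}$. This function equals $1$ on $B(z,R)$, vanishes outside $B(z,2R)$ and is $R^{-1}$-Lipschitz. Hence for $t\le R$ we have
\begin{equation}\label{cancel}
\Big|\int w\,(Ah-h)\Big|\le\frac tR\int_{B(z,3R)}h .
\end{equation}
For a unit vector $v\in\RR^q$, we say that $h$ \emph{has axis $v$} if $h(g)$ depends only on $gv$.

\begin{lemma}\label{product}
Let $h,h'$ have axes $v,v'$ with $\angle(v,v')\ge s>0$, and let $A,A'$ be averages of radius $t$. Then $(Ah)(A'h')=A''(hh')$ for some average $A''$ of radius $2t/s$.
\end{lemma}

\begin{proof}
Let $\xi,\xi'$ be the basis dual to $v,v'$ in their span. Then $|\xi|=|\xi'|\le1/s$. For $X,X'\in B(0,t)$ put $W=(Xv)\xi^{\mathsf T}+(X'v')\xi'^{\mathsf T}$. We have $Wv=Xv$, $Wv'=X'v'$ and $|W|\le2t/s$. Therefore $h(g+X)h'(g+X')=(hh')(g+W)$ for all $g$. Now integrate over $X$ and $X'$.
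\end{proof}

\section{A special case}\label{special}

In this section we formulate the avoidance result and apply it to diagonal forms, where the resonant sets are hyperplanes.

A \emph{cylinder} in $E$ is a set $Z=\{g:gv\in Y\}$, given together with a unit vector $v\in\RR^q$, its \emph{axis}, and a nonempty closed set $Y\subset\RR^p$, its \emph{base}. Note that $\dist(g,Z)=\dist(gv,Y)$. We write $\angle(Z,Z')$ for the distance between the axes in $\PP^{q-1}$.

\begin{definition}
Let $\Omega\subset E$ be a closed ball, $\kappa>0$ and $0<\sigma\le\min\{\kappa,1/2\}$. Let $\sZ=(\sZ_j,u_j)_{j\ge1}$, where each $\sZ_j$ is a finite family of cylinders and $0<u_{j+1}\le u_j/2$. We call $\sZ$ \emph{$(\kappa,\sigma)$-critical on $\Omega$} if there is $C$ such that the following hold for all large $j$, with $u=u_j$.
\begin{enumerate}
\item[(C1)] The base $Y$ of every $Z\in\sZ_j$ satisfies $\vol(Y^{(\delta)}\cap B(y,r))\le C\delta^\kappa r^{p-\kappa}$ for all $y\in\RR^p$ and $\delta,r>0$.
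\item[(C2)] There is $\rho\in[u^{1-\sigma},u^\sigma]$ such that, for every $g\in\Omega$ and every closed ball $J\subset\PP^{q-1}$ of radius $s\in[u,1]$,
\[
\#\{Z\in\sZ_j:\ \dist(g,Z)\le\rho,\ \text{the axis of $Z$ is in }J\}\le Cs^\sigma(\rho/u)^\kappa .
\]
\item[(C3)] For every $s\in[u,1]$,
\[
\sum_{\substack{Z\ne Z'\in\sZ_j\\ \angle(Z,Z')\le s}}\max\{\angle(Z,Z'),u\}^{-\kappa}\le Cs^\sigma u^{-2\kappa}.
\]
\end{enumerate}
We put
\[
\Bad(\sZ)=\Big\{g\in\Omega:\ \liminf_{j\to\infty}\ u_j^{-1}\inf_{Z\in\sZ_j}\dist(g,Z)>0\Big\}.
\]
\end{definition}

Condition (C2) concerns only a scale $\rho$ that is much larger than $u$. In the applications it is an elementary count of lattice points. The following proposition will be proved in the next section.

\begin{proposition}\label{avoid}
If $\sZ^1,\sZ^2,\dots$ are $(\kappa,\sigma)$-critical on $\Omega$, then $\bigcap_\nu\Bad(\sZ^\nu)$ has Hausdorff dimension $D$.
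\end{proposition}

\begin{proof}[Proof of Theorem \ref{diag} assuming Proposition \ref{avoid}]
Take $p=1$ and $q=n$, and let $\Omega\subset\RR^n$ be any closed ball disjoint from the coordinate hyperplanes. For primitive $x\in\ZZ^n$ let $Z_x=\{a:\sum_ia_ix_i^n=0\}$. This is a cylinder with base $\{0\}$ and axis proportional to $(x_1^n,\dots,x_n^n)$. Put $T=2^j$ and $u=u_j=T^{-n}$. Let $\sZ_j$ consist of the distinct hyperplanes $Z_x$ with $T\le|x|<2T$ that meet $\Omega$. Choose one $x$ for each of them, with nonnegative coordinates if $n$ is even. We claim that $\sZ$ is $(1,\sigma)$-critical with $\sigma=1/(3n^2)$. Condition (C1) is clear.

Since $Z_x\in\sZ_j$ meets $\Omega$, at least two coordinates of $x$ have absolute value $\gg T$. At the cost of a constant factor in the counts, we may suppose that these are $x_1$ and $x_2$. Let $Z_y\in\sZ_j$ satisfy $\angle(Z_x,Z_y)\le t$, where $t$ is at most a small constant. Then $|y_1|,|y_2|\gg T$, and $|(x_i/x_1)^n-(y_i/y_1)^n|\ll t$ for all $i$. By our choice of signs, this gives
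\begin{equation}\label{ratios}
\Big|\frac{x_i}{x_1}-\frac{y_i}{y_1}\Big|\,\max\Big\{\Big|\frac{x_i}{x_1}\Big|,\Big|\frac{y_i}{y_1}\Big|\Big\}^{n-1}\ll t .
\end{equation}
In particular,
\begin{equation}\label{ratios2}
|x_1y_2-x_2y_1|\ll tT^2,\qquad |x_i/x_1-y_i/y_1|\ll t^{1/n}\quad(i\ge3).
\end{equation}

For (C2) take $\rho=1/T$. By covering $J$ with boundedly many smaller balls, we may assume that $s$ is small. Fix $Z_x$ with axis in $J$, and consider all $Z_y$ with axis in $J$. Since $s^{1/n}T\ge1$, \eqref{ratios2} leaves $O(T(s^{1/n}T)^{n-2})$ choices for $(y_1,y_3,\dots,y_n)$. For $a\in\Omega$, the condition $\dist(a,Z_y)\le\rho$ implies $|\sum_ia_iy_i^n|\ll T^{n-1}$, which leaves $O(1)$ choices for $y_2$. The total is $\ll s^{1/3}T^{n-1}=s^{1/3}\rho/u$.

For (C3), let $N(t)$ be the number of pairs $Z_x\ne Z_y$ in $\sZ_j$ with $\angle(Z_x,Z_y)\le t$. We show that
\begin{equation}\label{Nt}
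N(t)/t\ll T^{2n}\big(t^{1/3}+T^{-1/(2n)}\log T\big)\qquad(u\le t\le2).
\end{equation}
This is trivial unless $t$ is small. Fix $x_1,x_2$, with greatest common divisor $e$. The determinant in \eqref{ratios2} takes $O(tT^2/e+1)$ values, each for $O(e)$ pairs $(y_1,y_2)$. Hence there are $O(tT^4+T^2\log T)$ choices for $(x_1,x_2,y_1,y_2)$. For each $i\ge3$ there are $O(T)$ choices for $x_i$, and then $O(t^{1/n}T)$ for $y_i$. Therefore
\[
N(t)/t\ll T^{2n}\big(t^{1-2/n}+(tT^n)^{-2/n}\log T\big).
\]
This proves \eqref{Nt} for $t\ge T^{-5/2}$.

Let $t<T^{-5/2}$. Since $x$ and $y$ are not proportional, some $i$ has $|x_i/x_1-y_i/y_1|\gg T^{-2}$. By \eqref{ratios} we then have $|x_i|\ll T^{1-1/(2n)}$, so that $i\ge3$ when $T$ is large. This saves a factor $T^{-1/(2n)}$ in the preceding count, and \eqref{Nt} follows because $tT^n\ge1$.

Summing \eqref{Nt} over dyadic $t\in[u,2s]$, we find that the sum in (C3) is
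\[
\ll T^{2n}\big(s^{1/3}+T^{-1/(2n)}\log^2T\big)\ll s^\sigma u^{-2}.
\]
This proves the claim, so $\dim\Bad(\sZ)=n$.

Removing the countably many hyperplanes $Z_x$ and the boundary of $\Omega$ does not change the dimension. A remaining point $a$ is at a distance bounded below from the hyperplanes that miss $\Omega$. Hence it satisfies $\dist(a,Z_x)\gg_a|x|^{-n}$ for every primitive $x$. This means that $|\sum_ia_ix_i^n|\gg_a1$ for primitive $x$, and therefore for all $x\ne0$.
\end{proof}

\section{Proof of Proposition \ref{avoid}}\label{proof}

Write $\Omega=B(z_0,50\theta)$ and $\Omega_0=B(z_0,10\theta)$, and let $Q$ be a cube of diameter $\theta$ centered at $z_0$. Put $\tau=\sigma^2/2$. We fix one critical sequence $\sZ$ and construct an obstacle system for it. The system depends on a large integer $L$ and a small number $c$. Implied constants may depend on $\sZ$, $\Omega$, $\kappa$ and $\sigma$, but not on $L$, $c$ or any index.

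Fix $j$, and let $u=u_j$ and $\rho$ be as in (C2). Put $r_k=2^ku$, and let $K$ be the largest integer with $6r_K\le\rho$. We consider only those $j$ that are so large that (C1)--(C3) hold and
\begin{equation}\label{large}
2^K\ge u^{-\sigma/2}\ge2,\qquad u^{\sigma/2}\le\theta/2 .
\end{equation}
In particular $r_K\le u^\sigma\le\theta/2$ and $2^{-K}\ge u$.

Let $A_kh(g)=\av{h}{g,r_k}$ and $\Delta_k=A_k-A_{k+1}$. These operators commute. For $Z\in\sZ_j$, let $h_Z$ be the indicator function of $Z^{(4u)}$. It has the same axis as $Z$. For $J\subset\PP^{q-1}$, let $f_J$ be the sum of the $h_Z$ with axis in $J$, and let $f$ be the sum of all the $h_Z$. Put
\[
N_i(s)=\sum_{Z\ne Z',\ \angle(Z,Z')\le s}(A_ih_Z)(A_ih_{Z'}).
\]
Let $\sJ_0$ be the trivial partition of $\PP^{q-1}$. For $i\ge1$, let $\sJ_i$ be the Voronoi partition of a maximal $2^{-i}$-separated set. Each cell of $\sJ_i$ lies in a ball of radius $2^{-i}$, and is within distance $2^{-i}$ of $O(1)$ cells.

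We first express the hypotheses in this notation. By (C1) and Fubini's theorem,
\begin{equation}\label{thin}
\vol(Z^{(\delta)}\cap B(g,r))\ll(\delta/r)^\kappa r^D,\qquad\text{so that}\qquad A_ih_Z\ll2^{-\kappa i}\one_{Z^{(5r_i)}}.
\end{equation}
Hence $A_K^2h_Z\ll(u/\rho)^\kappa\one_{Z^{(\rho)}}$, and (C2) gives
\begin{equation}\label{top}
A_K^2f_J\ll2^{-\sigma i}\quad\text{on }\Omega\qquad(J\in\sJ_i,\ 0\le i\le K).
\end{equation}

Next, let $Z,Z'$ have axes $v,v'$ with $\angle(v,v')=t$. Write $v'=\pm\sqrt{1-t^2}\,v+te$, where $e$ is a unit vector orthogonal to $v$. The entries of $gv$ and $ge$ are part of an orthonormal coordinate system on $E$. If $gv$ is fixed and $g\in\Omega$, then $gv'$ lies in a ball of radius $O(t)$. Applying (C1) to both bases, or only to the first when $t<\delta$, we get
\[
\vol(\Omega\cap Z^{(\delta)}\cap Z'^{(\delta)})\ll\delta^{2\kappa}\max\{t,\delta\}^{-\kappa}.
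\]
Taking $\delta=5r_i$ and using \eqref{thin} and (C3), we obtain
\begin{equation}\label{pairs}
\int_\Omega N_i(s)\ll s^\sigma\qquad(u\le s\le1,\ 0\le i\le K).
\end{equation}

We now define the classes of obstacles. For $0\le k<K$ put
\[
\Phi_k=\sum_{i=0}^k\Big(\sum_{J\in\sJ_i}(\Delta_kf_J)^2+N_i(2^{-k})\Big),\qquad M_k(z)=\sup_{R\ge r_k}\av{\one_{\Omega_0}\Phi_k}{z,R},
\]
\[
\lambda_k=2^{\tau(L-k)/2},\qquad O_k=\{z\in E:\ M_k(z)>\lambda_k\}.
\]
The first part of $\Phi_k$ measures the change in the density of the cylinders between two consecutive scales. The second counts nearby pairs that are almost parallel. The first lemma says that the density stays under control as long as the sets $O_k$ are avoided.

\begin{lemma}\label{coarse}
Let $0\le i\le l<K$, and suppose that $z\in Q$ lies in no $O_b$ with $l\le b<K$. Then for $0<R\le4\theta$,
\[
\av{\sum_{J\in\sJ_i}(A_l^2f_J)^2}{z,R}\ll2^{-\sigma i}+\lambda_l .
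\]
\end{lemma}

\begin{proof}
We have
\[
A_l^2f_J=A_K^2f_J+\sum_{b=l}^{K-1}(A_b+A_{b+1})\Delta_bf_J .
\]
By \eqref{top}, on $\Omega$ we have $\sum_J(A_K^2f_J)^2\le(A_K^2f)\max_JA_K^2f_J\ll2^{-\sigma i}$. Since $i\le b$, Jensen's inequality gives
\[
\sum_J\big((A_b+A_{b+1})\Delta_bf_J\big)^2\ll A_{b+1}\Phi_b .
\]
The ball $B(z,R+r_{b+1})$ lies in $\Omega_0$ and has radius at least $r_b$. Hence
\[
\av{A_{b+1}\Phi_b}{z,R}\ll\av{\Phi_b}{z,R+r_{b+1}}\le\lambda_b .
\]
Since $\sum_{b\ge l}\lambda_b^{1/2}\ll\lambda_l^{1/2}$, the lemma follows from Minkowski's inequality.
\end{proof}

The next lemma shows that transversal pairs contribute little to the change in density.

\begin{lemma}\label{variance}
Let $0\le i\le k<K$, $0<s\le1$ and $R\ge2r_{k+1}/s$. For every $z\in E$,
\begin{multline*}
\int_{B(z,R)}\sum_{J\in\sJ_i}(\Delta_kf_J)^2\ll2^{-\kappa k}\int_{B(z,3R)}f+\int_{B(z,2R)}N_{k+1}(s)\\
+\frac{r_k}{sR}\int_{B(z,3R)}\ \sum_{\angle(Z,Z')>s}h_Zh_{Z'} .
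\end{multline*}
\end{lemma}

\begin{proof}
Let $w$ be as in \eqref{cancel}. The left side is at most
\[
\int w\sum_J(\Delta_kf_J)^2\le\sum_{Z,Z'}\Big|\int w\,(\Delta_kh_Z)(\Delta_kh_{Z'})\Big| .
\]
Note that $|\Delta_kh_Z|\ll A_{k+1}h_Z$. By \eqref{thin} and \eqref{move}, the terms with $Z=Z'$ give the first term of the bound. The terms with $Z\ne Z'$ and $\angle(Z,Z')\le s$ give the second.

Suppose that $\angle(Z,Z')>s$. By Lemma \ref{product}, the product $(\Delta_kh_Z)(\Delta_kh_{Z'})$ is a sum of four averages of $h_Zh_{Z'}$ of radius $2r_{k+1}/s$, two with a plus sign and two with a minus sign. Apply \eqref{cancel} to each of them. The main terms cancel, and the errors give the third term.
\end{proof}

We can now specify when $O_k$ is announced. Put $l=2k+L$, so that $\lambda_l=2^{-\tau k}$, and set
\[
R_k=\begin{cases}\min\{\theta,4^{l+1}u\}&\text{if }l<K,\\ \theta&\text{if }l\ge K.\end{cases}
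\]
Then $2r_k\le R_k\le\theta$. If $l\ge K$, then $1/u\le2^{2l/\sigma}$ by \eqref{large}. Hence in both cases
\begin{equation}\label{lead}
R_k/r_k\ll2^{2l/\sigma}\le2^{4(k+L)/\sigma}.
\end{equation}

\begin{lemma}\label{key}
Let $0\le k<K$, and suppose that $z\in Q$ lies in no $O_b$ with $k<b<K$. Then
\[
\av{\one_{\Omega_0}\Phi_k}{z,R}\ll(k+1)2^{-\tau k}\qquad\text{for all }R\ge R_k .
\]
\end{lemma}

\begin{proof}
It suffices to bound the contribution of each $i\le k$ by $O(2^{-\tau k})$.

\textbf{Case 1: $R\ge\theta$.} It is enough to bound the integrals over $\Omega_0$. For $N_i(2^{-k})$ this is \eqref{pairs}. For the other term, apply Lemma \ref{variance} to the ball $\Omega_0$ with $s=u^{\sigma/2}$. This is allowed because $2r_{k+1}/s\le2u^{\sigma/2}\le\theta$. By \eqref{move} and \eqref{top}, the first integral in that lemma is at most $\int_\Omega A_K^2f\ll1$. By \eqref{pairs}, the second is $\ll s^\sigma=u^\tau$. By Lemma \ref{product} and \eqref{move}, the third is at most $\int_\Omega N_{k+1}(1)\ll1$. The total is
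\[
\ll2^{-\kappa k}+u^\tau+u^{\sigma/2}\ll2^{-\tau k}.
\]

\textbf{Case 2: $R<\theta$.} Now $k<l<K$ and $R\ge4^{l+1}u$. Put $s=2^{-l}$. Lemma \ref{coarse}, applied to $\sJ_0$ and to $\sJ_k$, gives
\begin{equation}\label{twobounds}
\av{(A_l^2f)^2}{z,4R}\ll1,\qquad\av{\sum_{J\in\sJ_k}(A_l^2f_J)^2}{z,4R}\ll2^{-\tau k}.
\end{equation}
Since $z\notin O_l$, we also have
\begin{equation}\label{near}
\av{N_a(s)}{z,2R}\le\lambda_l=2^{-\tau k}\qquad(0\le a\le l).
\end{equation}
The operators $A_i$ and $A_l^2$ are averages of radius $2r_l$, and $4r_l/s\le R$. So if $\angle(Z,Z')>s$, then Lemma \ref{product} and \eqref{move} give
\begin{equation}\label{far}
\int_{B(z,R)}(A_ih_Z)(A_ih_{Z'})\le\int_{B(z,3R)}h_Zh_{Z'}\le\int_{B(z,4R)}(A_l^2h_Z)(A_l^2h_{Z'}).
\end{equation}

Consider first $N_i(2^{-k})$. The pairs with $\angle(Z,Z')\le s$ are covered by \eqref{near}. For the remaining pairs we use \eqref{far}, the pointwise inequality
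\[
\sum_{\angle(Z,Z')\le2^{-k}}(A_l^2h_Z)(A_l^2h_{Z'})\ll\sum_{J\in\sJ_k}(A_l^2f_J)^2,
\]
and \eqref{twobounds}. This gives $\av{N_i(2^{-k})}{z,R}\ll2^{-\tau k}$.

For the other term, apply Lemma \ref{variance} and divide by $\vol B(z,R)$. By \eqref{move}, the Cauchy--Schwarz inequality and \eqref{twobounds}, we have $\av{f}{z,3R}\ll\av{A_l^2f}{z,4R}\ll1$. So the first term is $\ll2^{-\kappa k}$. The second is $\ll2^{-\tau k}$ by \eqref{near}. By \eqref{far} and \eqref{twobounds}, the third is $\ll r_k/(sR)\le2^{k-l}\le2^{-k}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{avoid}]
We first verify \eqref{obst} for $O_k$, with the radii $r_k$ and $R_k$. Let $z$ be as in Lemma \ref{key}, and let $y\in O_k^{(r_k)}\cap B(z,R_k)$. Since $y$ is within $2r_k$ of a point of $O_k$, we have $M_k(y)>3^{-D}\lambda_k$. For $R\ge R_k$ we have $B(y,R)\subset B(z,2R)$, and so
\[
\av{\one_{\Omega_0}\Phi_k}{y,R}\ll(k+1)2^{-\tau k}=(k+1)2^{-\tau(k+L)/2}\lambda_k .
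\]
If $L$ is large, this is less than $3^{-D}\lambda_k$, uniformly in $j$ and $k$. Thus $y$ is the center of a ball contained in $B(z,2R_k)$ on which $\one_{\Omega_0}\Phi_k$ has mean value greater than $3^{-D}\lambda_k$. By the Hardy--Littlewood maximal inequality,
\[
\vol\big(O_k^{(r_k)}\cap B(z,R_k)\big)\ll\lambda_k^{-1}\int_{B(z,2R_k)}\one_{\Omega_0}\Phi_k .
\]
By Lemma \ref{key} again, \eqref{obst} holds with
\begin{equation}\label{pk}
p_k\ll(k+1)2^{-\tau(k+L)/2}.
\end{equation}

We add one more obstacle, namely $O_*=\bigcup_{Z\in\sZ_j}Z^{(cu)}$, with the radii $r_*=cu$ and $R_*=u$, where $0<c\le1/2$. Since $r_k\ge2r_*$ for all $k$, we need \eqref{obst} only at points $z\in Q$ outside all the $O_k$. At such a point, Lemma \ref{coarse} with $i=l=0$ and $R\to0$ gives $A_0^2f(z)\ll\lambda_0^{1/2}$. If $Z^{(2cu)}$ meets $B(z,u)$, then $\dist(z,Z)\le2u$, and so $A_0^2h_Z(z)=1$. Hence there are only $O(\lambda_0^{1/2})$ such cylinders. By \eqref{thin}, the bound \eqref{obst} holds for $O_*$ with
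\begin{equation}\label{pstar}
p_*\ll2^{\tau L/4}c^\kappa .
\end{equation}

Taking these obstacles for all large $j$, we get an obstacle system on $Q$. Every point of $Q$ that avoids it belongs to $\Bad(\sZ)$. Let $0<\gamma\le\sigma\tau/16$, so that $\gamma<\kappa$. Given $r$ and $k$, at most one $j$ has $r\le2^ku_j<2r$. Likewise, at most one $j$ has $r\le cu_j<2r$. By \eqref{lead}, \eqref{pk} and \eqref{pstar}, the $\gamma$-potential is
\[
\ll\sum_{k\ge0}(k+1)2^{-\tau(k+L)/4}+2^{\tau L/4}c^{\kappa-\gamma}.
\]
This can be made arbitrarily small by choosing first $L$ and then $c$.

Apply the construction to each $\sZ^\nu$, making the potential at most $2^{-\nu}c_D\gamma$, and take the union of the resulting systems. Lemma \ref{game} gives $\dim\bigcap_\nu\Bad(\sZ^\nu)\ge D-\gamma$. Now let $\gamma\to0$.
\end{proof}

\section{Proof of the main theorem}\label{final}

Let $\mu$ be the invariant probability measure on $X_n$. We use the mean value formula of Siegel \cite{Si} and Rogers \cite{Ro}. For $1\le k<n$ and Borel $\varphi\ge0$ on $(\RR^n)^k$, it states that
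\begin{equation}\label{rogers}
\int_{X_n}\ \sum_{\substack{x_1,\dots,x_k\in\Lambda\\ \text{linearly independent}}}\varphi(x_1,\dots,x_k)\,d\mu(\Lambda)=\int_{(\RR^n)^k}\varphi .
\end{equation}

\begin{lemma}\label{count}
Let $n\ge3$. The number of linearly independent pairs $x,y\in\ZZ^n$ with $|x|,|y|\le2T$ and $\angle(x,y)\le t$ is $O(T^{2n}t^{n-1})$.
\end{lemma}

\begin{proof}
The lattices $g\ZZ^n$ for which $g$ and $g^{-1}$ have operator norm at most $2$ form a set of positive measure in $X_n$. For such $g$, each of our pairs satisfies $|gx|,|gy|\le4T$ and $\angle(gx,gy)\le16t$. These inequalities define a subset of $(\RR^n)^2$ of volume $O(T^{2n}t^{n-1})$. Apply \eqref{rogers} to its indicator function.
\end{proof}

\begin{proof}[Proof of Theorem \ref{geom}]
Take $p=q=n$, and let $\Omega$ be any closed ball of matrices of positive determinant. Let $C_0$ bound the operator norms of $g$ and $g^{-1}$ on $\Omega$. Put
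\[
Y=\{y\in\RR^n:\ C_0^{-1}\le|y|\le C_0,\ \RR y\in\cM\}.
\]
For primitive $x\in\ZZ^n$, taken up to sign, let $Z_x$ be the cylinder with axis $x/|x|$ and base $Y$. Then
\begin{equation}\label{compare}
\dist(g,Z_x)\asymp\angle(gx,\cM)\qquad(g\in\Omega).
\end{equation}
Put $T=2^j$, $u=u_j=T^{-n/\kappa}$ and $\sZ_j=\{Z_x:T\le|x|<2T\}$. Since $\kappa<n$, we have $u_{j+1}\le u_j/2$. We check that $\sZ$ is $(\kappa,\sigma)$-critical for some $\sigma$ depending only on $n$ and $m$.

For $\delta\le r$, the part of $Y$ in a ball of radius $2r$ can be covered by $O((r/\delta)^{m+1})$ balls of radius $\delta$. Since $m+1=n-\kappa$, this gives (C1). For $\delta>r$ the bound in (C1) is trivial.

For (C2) take $\rho=1/T=u^{\kappa/n}$. The matrices $g\in\Omega$ act on $\PP^{n-1}$ by uniformly bi-Lipschitz maps. So the directions of the vectors $x$ counted in (C2) lie in $O((sT+1)^m)$ balls of radius $1/T$. The integer vectors of length less than $2T$ with direction in one such ball lie within distance $O(1)$ of a segment of length $4T$, and there are $O(T)$ of them. Since $s\ge u$, the total is
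\[
\ll(s+1/T)^mT^{m+1}\ll s^{m\kappa/n}(\rho/u)^\kappa .
\]

By Lemma \ref{count}, the pairs with $t/2<\angle(x,y)\le t$ contribute $O(T^{2n}t^{m})$ to the sum in (C3). Summing over $t=s,s/2,s/4,\dots$ gives $O(s^mu^{-2\kappa})$, as required.

Now apply Proposition \ref{avoid} to the sequences attached to countably many $m$-sets. It gives a subset of $\Omega$ of dimension $n^2$. Each $Z_x$ has dimension at most $n^2-\kappa$, so we may remove all of them without changing the dimension. By \eqref{compare}, for each remaining $g$ and each of the sets $\cM$ we have
\[
\angle(gx,\cM)\gg_{g,\cM}|x|^{-n/\kappa}
\]
for all primitive $x$, and hence for all nonzero $x\in\ZZ^n$. Thus $(\det g)^{-1/n}g\ZZ^n\in\Bad(\cM)$.

The map $g\mapsto(\det g)^{-1/n}g\ZZ^n$ is a submersion onto $X_n$ with one-dimensional fibers, so it lowers Hausdorff dimension by at most one. Since $\Omega$ was arbitrary, the theorem follows.
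\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $F$ has no nontrivial real zero, then $\Bad(F)=X_n$. Otherwise its zero set $\cM\subset\PP^{n-1}$ is a compact smooth hypersurface. It is therefore an $m$-set with $m=n-2>0$ and $\kappa=1$. Since $F$ vanishes to first order on $\cM$, we have $|F(x)|\asymp|x|^n\angle(x,\cM)$. Hence $\Bad(F)=\Bad(\cM)$, and Theorem \ref{geom} applies.
\end{proof}

Finally, we justify the statement that the degree $n$ is the borderline. This is a routine consequence of known results.

\begin{proposition}\label{sharp}
Let $F$ be a nonsingular indefinite form of degree $d$ in $n\ge3$ variables. If $d>n$, then $\Bad(F)$ has full measure. If $d\le n$, then it has measure zero and dimension at most $n^2-1-(n-d)/d$.
\end{proposition}

\begin{proof}
Let $S_c=\{x\ne0:|F(x)|<c\}$, and let $S_{c,T}$ be the part of $S_c$ with $T\le|x|\le2T$. For large $T$ we have $\vol S_{c,T}\asymp cT^{n-d}$. If $d>n$, then $\vol S_c=c^{n/d}\vol S_1$ tends to $0$ with $c$, and the claim follows from \eqref{rogers} with $k=1$.

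For $d\le n$ we use the fact that the lattices missing a Borel set $S\subset\RR^n\setminus\{0\}$ have measure $O(1/\vol S)$; see \cite{AM1}. Since $S_c$ has infinite volume, $\Bad(F)$ is null. Suppose that $|F|\ge2c$ on $\Lambda\setminus\{0\}$. There is $c'>0$, depending only on $F$ and $c$, such that $g\Lambda$ misses $S_{c,T}$ whenever $T\ge1$ and $|g-I|\le c'T^{-d}$. So the $c'T^{-d}$-neighborhood of the set of these lattices $\Lambda$ has measure $O_c(T^{d-n})$. This bounds the upper box dimension of each compact part of that set by $n^2-1-(n-d)/d$. Now take the union over $c=1,1/2,1/3,\dots$.
\end{proof}

\end{document}
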